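# The stability manifold of the projective plane is connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We combine numerical tilts of hearts with the theory of exceptional bundles to classify all Bridgeland stability conditions on the projective plane. Each of them is geometric or algebraic. Hence the known principal component is the whole stability manifold, which is therefore connected and contractible. Along the way we determine how an arbitrary t-structure can truncate a skyscraper sheaf.

*Keywords:* stability condition, heart fan, exceptional bundle, projective plane.
*2020 Mathematics Subject Classification:* 14F08, 18G80, 14J60, 16G20.

## Introduction

The stability conditions on a triangulated category form a complex manifold [Br1]. For the derived category of a smooth projective variety this manifold is non-empty [Li2]. Once a stability condition is known, its connected component can be explored by wall-crossing, but that method cannot detect other components.

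The projective plane is the basic example. It carries ***geometric*** stability conditions, for which all skyscraper sheaves are stable of the same phase, and ***algebraic*** ones, which come from exceptional collections. Chunyi Li [Li1] proved that together they form a contractible component $\operatorname{Stab}^\dagger(\mathbb P^2)$. Whether there are other components has, to our knowledge, remained open. We show that there are none.

**Theorem A** (Theorem 6.1 and Corollary 6.2). *Let $\mathsf D$ be the bounded derived category of coherent sheaves on the complex projective plane.*

1. *Every stability condition on $\mathsf D$ is geometric or algebraic.*
2. *The manifold $\operatorname{Stab}(\mathbb P^2)$ is connected and contractible.*
3. *Every heart of finite length in $\mathsf D$ is generated by shifts of the members of an exceptional triple.*

The proof sorts stability conditions by the Harder–Narasimhan (HN) filtration of a skyscraper sheaf $\mathcal O_x$. For illustration, take the heart generated by $\mathcal O$, $\mathcal O(-1)[1]$, $\mathcal O(-2)[2]$, and give these objects phases $\varphi_0,\varphi_1,\varphi_2$. The Koszul resolution of $\mathcal O_x$ yields the following.

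| phases | HN factors of $\mathcal O_x$ |
|---|---|
| $\varphi_0<\varphi_1<\varphi_2$ | $\mathcal O_x$ |
| $\varphi_1<\varphi_2<\varphi_0$ | $\mathcal O,\ \mathcal I_x[1]$ |
| $\varphi_2<\varphi_1<\varphi_0$ | $\mathcal O,\ \mathcal O(-1)^{\oplus2}[1],\ \mathcal O(-2)[2]$ |

We prove that, up to duality and with other exceptional bundles in place of the line bundles, a generic stability condition always follows one of these three patterns.

The middle pattern is the hard one, because it supplies too few semistable objects to generate a heart. For it we use two facts related to the heart fan of Broomhead, Pauksztello, Ploog and Woolf [BPPW]. Much as heart cones of nearby hearts meet in faces, a central charge singles out at most one heart among those near a given one. And the heart fan of a length category is complete, so a candidate heart exists for every charge. We take the candidate from the heart fan of a wild Kronecker quiver, at a ray outside the $g$-fan.

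Our arguments use special properties of the plane, and they leave the following open.

**Del Pezzo question.** Is the stability manifold of every del Pezzo surface connected?

**Projective space question.** Is $\operatorname{Stab}(\mathbb P^n)$ connected for $n\ge3$?

### Motivation and relation to other work

The whole stability manifold is known for curves [Br1, Ma, Ok]. It is also known for surfaces with finite Albanese morphism, where every numerical stability condition is geometric [FLZ] and the geometric ones form a connected set [De]. On the plane, the results of [Li1] and [FLLQ] concern the principal component. By Theorem A they describe the entire manifold.

For curves, the decisive input is a lemma of Gorodentsev, Kuleshov and Rudakov [GKR] on truncations of a sheaf. Our replacement for it is the following statement, which applies to every t-structure.

**Theorem B** (Theorem 3.1). *Let $A\to\mathcal O_x\to B$ be an exact triangle with $A,B\ne0$ and $\operatorname{Hom}^{\le0}(A,B)=0$. Then there is an exceptional bundle $E$ of rank $r$ such that $A\cong E^{\oplus r}$ or $B\cong E^{\oplus r}[2]$.*

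Two special cases are the closest earlier results.

- Pirozhkov [Pi] treats triangles coming from semiorthogonal decompositions, where $\operatorname{Hom}^j(A,B)$ vanishes for all $j$.
- Bayer and Macrì [BM1], for the local plane, and Li [Li1] find these triangles on the walls of the geometric chamber.

Several techniques are borrowed. Deducing rigidity of cohomology sheaves from a spectral sequence goes back to Kuleshov and Orlov [KO], and Lemma 2.2 is a form of Mukai's lemma. Lemma 5.2 adapts Bridgeland's way of bounding cohomology sheaves by skyscraper sheaves [Br2]. Uniqueness statements like Proposition 1.2(3) occur in [Br1] and [FLZ]. In Lemma 5.3, semistability is tested by an orthogonal object as in [Sc], and the sign found there is an elementary instance of the positivity lemma of [BM2].

### Notation and terminology

We work over $\mathbb C$. Outside Section 1, $\mathsf D=\mathsf D^b(\operatorname{coh}\mathbb P^2)$, so $K(\mathsf D)\cong\mathbb Z^3$. We write $\operatorname{Hom}^j(X,Y)=\operatorname{Hom}(X,Y[j])$, and $\hom$ for the dimension of $\operatorname{Hom}$. Angle brackets denote extension closure. A ***heart*** is the heart of a bounded t-structure.

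Stability conditions $\sigma=(Z,P)$ satisfy the support property with respect to $K(\mathsf D)$. For an interval $I$, the category $P(I)$ is generated by the semistable objects with phase in $I$.

An ***exceptional triple*** is an exceptional collection $(E_1,E_2,E_3)$ of vector bundles. An ***exceptional heart*** is a category
$$\langle E_1[n_1],E_2[n_2],E_3[n_3]\rangle\qquad\text{with } n_1>n_2>n_3 .$$
We call $\sigma$ ***algebraic*** if $P(t,t+1]$ is an exceptional heart for some $t\in\mathbb R$. Appendix A states the general results that we quote.

## 1. Heart cones of nearby hearts

In this section $\mathsf D$ is any triangulated category. We extend the intersection property of the heart fan slightly, and prove a related uniqueness statement.

The ***heart cone*** of a heart $\mathsf H$ is
$$C(\mathsf H)=\{v\in\operatorname{Hom}(K(\mathsf D),\mathbb R)\mid v(h)\ge0\text{ for all }h\in\mathsf H\}.$$
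A ***stability function*** on $\mathsf H$ is a homomorphism $Z\colon K(\mathsf D)\to\mathbb C$ sending each non-zero object of $\mathsf H$ to the open upper half-plane or the negative real axis. Then $\operatorname{Im}Z\in C(\mathsf H)$. We write $\mathsf H[{\ge}m]=\langle\mathsf H[j]\mid j\ge m\rangle$, and similarly $\mathsf H[{\le}m]$.

**Definition 1.1.** Hearts $\mathsf A$ and $\mathsf B$ are ***nearby*** if $\mathsf B\subseteq\langle\mathsf A[1],\mathsf A,\mathsf A[-1]\rangle$.

This relation is symmetric. Indeed, taking right orthogonals in $\mathsf B[{\ge}0]\subseteq\mathsf A[{\ge}{-1}]$ gives $\mathsf A\subseteq\mathsf B[{\le}1]$, and dually $\mathsf A\subseteq\mathsf B[{\ge}{-1}]$. Any two hearts contributing to one heart fan are nearby, and for them part (2) below is the fan property of [BPPW, §3].

**Proposition 1.2.** *Let $\mathsf A$ and $\mathsf B$ be nearby hearts.*

1. *If $b\in\mathsf B$ has $\mathsf A$-cohomology objects $a^{-1},a^0,a^1$, then $a^{-1}[1]\in\mathsf B$ and $a^1[-1]\in\mathsf B$.*
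2. *$C(\mathsf A)\cap C(\mathsf B)$ is the face of $C(\mathsf A)$ consisting of those $v$ which vanish on $\mathsf A\cap\mathsf B[1]$ and on $\mathsf A\cap\mathsf B[-1]$.*
3. *If some $Z$ is a stability function on both hearts, then $\mathsf A=\mathsf B$.*

*Proof.* (1) There is a triangle $a^{-1}[1]\to b\to b'$ with $b'\in\langle\mathsf A,\mathsf A[-1]\rangle\subseteq\mathsf B[{\le}1]$. So $a^{-1}[1]$ is an extension of $b$ by $b'[-1]$, and lies in $\mathsf B[{\le}0]$. It also lies in $\mathsf A[1]\subseteq\mathsf B[{\ge}0]$, hence in $\mathsf B$. The argument for $a^1$ is dual.

(2) A vector in both cones is non-negative and non-positive on $\mathsf A\cap\mathsf B[\pm1]$. Conversely, if $v\in C(\mathsf A)$ vanishes on these subcategories, then (1) gives $v(b)=v(a^0)\ge0$ for all $b\in\mathsf B$.

(3) For $0\ne a\in\mathsf A\cap\mathsf B[\pm1]$, both $Z(a)$ and $-Z(a)$ would be values of a stability function on non-zero objects of its heart. This is impossible. So (1) gives $\mathsf B\subseteq\mathsf A$, and nested hearts are equal. ∎

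The heart fan of a length category is complete because of the following construction.

**Lemma 1.3** ([BKT, §3.1]; see [BPPW, §3]). *Let $\mathsf H$ be a heart of finite length and $v\in\operatorname{Hom}(K(\mathsf D),\mathbb R)$. The subcategories*
$$\mathsf T_v=\{h\mid v>0\text{ on all non-zero quotients of }h\},\qquad \overline{\mathsf F}_v=\{h\mid v\le0\text{ on all subobjects of }h\}$$
*form a torsion pair in $\mathsf H$. The tilt $\mathsf H_v=\langle\overline{\mathsf F}_v[1],\mathsf T_v\rangle$ is a heart with $v\in C(\mathsf H_v)$.*

The objects $h\in\overline{\mathsf F}_v$ with $v(h)=0$ are called ***$v$-semistable***. They form an abelian length category, whose simple objects are called ***$v$-stable***.

## 2. Exceptional bundles and almost rigid sheaves

This section involves only sheaves. We denote the slope by $\mu$, and use Serre duality in the form $\operatorname{Ext}^2(F,G)\cong\operatorname{Hom}(G,F(-3))^*$.

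### 2.1. Exceptional bundles

We need four classical results.

- **(E1)** Exceptional bundles are $\mu$-stable and are determined by their slopes. If $E,E'$ are exceptional of ranks $r,r'$ and $\delta=\mu(E')-\mu(E)$, then Riemann–Roch reads
$$\chi(E,E')=\tfrac12rr'\big(\delta^2+3\delta+r^{-2}+r'^{-2}\big).$$
See [DLP].
- **(E2)** A torsion-free Gieseker semistable sheaf $F$ with $\chi(F,F)>0$ is a direct sum of copies of one exceptional bundle [DLP].
- **(E3)** If $E,E'$ are exceptional and $\mu(E)\le\mu(E')$, then $\operatorname{Ext}^1(E,E')=0$ [Dr].
- **(E4)** Every exceptional bundle can be made the last member of an exceptional triple. Every exceptional pair of bundles can be made the two outer members of one. An exceptional triple generates $\mathsf D$ and satisfies $\operatorname{Ext}^{>0}(E_i,E_j)=0$ for all $i,j$ [GR, KO].

By stability and Serre duality, exceptional bundles satisfy
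$$\operatorname{Ext}^2(E,E')=0\quad\text{unless}\quad\mu(E')\le\mu(E)-3.\tag{2.1}$$

**Lemma 2.1.** *Let $E,E'$ be exceptional bundles of ranks $r,r'$ with $\delta=\mu(E')-\mu(E)>0$. Then $r'\hom(E,E')>r$. If $\delta\ge3$, then even $\hom(E,E')>r$.*

*Proof.* By (E3) and (2.1), $\hom(E,E')=\chi(E,E')$. For $\delta\ge3$ this exceeds $9rr'$. For $\delta<3$ we have $\operatorname{Hom}(E',E)=0=\operatorname{Ext}^2(E',E)$, so $\chi(E',E)\le0$. Therefore
$$\chi(E,E')\ge\chi(E,E')+\chi(E',E)=rr'\big(\delta^2+r^{-2}+r'^{-2}\big)>r/r'.\qquad∎$$

### 2.2. Almost rigid sheaves

**Lemma 2.2.** *Let $0\to F_1\to F\to F_2\to0$ and $0\to F_1'\to F'\to F_2'\to0$ be exact sequences of sheaves. Assume*
$$\operatorname{Hom}(F_1,F_2')=0,\qquad\operatorname{Ext}^2(F_2,F_1')=0,\qquad\operatorname{Ext}^1(F,F')=0 .$$
*Then $\operatorname{Ext}^1(F_1,F_1')=0=\operatorname{Ext}^1(F_2,F_2')$.*

*Proof.* The first and third assumptions give injections
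$$\operatorname{Ext}^1(F_1,F_1')\hookrightarrow\operatorname{Ext}^1(F_1,F')\hookrightarrow\operatorname{Ext}^2(F_2,F'),$$
$$\operatorname{Ext}^1(F_2,F_2')\hookrightarrow\operatorname{Ext}^1(F,F_2')\hookrightarrow\operatorname{Ext}^2(F,F_1').$$
Both composites factor through $\operatorname{Ext}^2(F_2,F_1')=0$. ∎

**Proposition 2.3.** *Let $f\colon F'\to F$ be a morphism of sheaves whose kernel and cokernel have total length at most one. Assume $\operatorname{Ext}^1(F,F')=0$, and let $T\subseteq F$ be the torsion subsheaf. Then $T$ maps injectively to $\operatorname{coker}f$, and $F/T$ is a direct sum of exceptional bundles.*

*Proof.* *Torsion:* Let $T'\subseteq F'$ be the torsion subsheaf. We have $\operatorname{Hom}(T,F'/T')=0$, and $\operatorname{Ext}^2(F/T,T')=0$ by Serre duality. So Lemma 2.2 gives
$$\operatorname{Ext}^1(T,T')=0=\operatorname{Ext}^1(F/T,F'/T').$$
The sheaves $T$ and $T'$ agree away from one point, so they have the same degree $d$. Hence
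$$-d^2=\chi(T,T')=\hom(T,T')+\dim\operatorname{Ext}^2(T,T').$$
Thus $d=0$ and $\operatorname{Hom}(T,T')=0$. So $T$ and $T'$ have finite length and disjoint supports, and therefore $f(T')=0$. Since $f^{-1}(T)=T'$, the sheaf $T$ meets the image of $f$ trivially.

*Torsion-free part:* Put $G=F/T$ and $G'=F'/T'$. Then $G'\subseteq G$ has colength at most one, and $\operatorname{Ext}^1(G,G')=0$.

Let $G_1\subseteq G$ be the first step of the Gieseker HN filtration. Put $G_2=G/G_1$, $G_1'=G_1\cap G'$ and $G_2'=G'/G_1'\subseteq G_2$. Then $\operatorname{Hom}(G_1,G_2')\subseteq\operatorname{Hom}(G_1,G_2)=0$. The sheaf $G_1'$ is $\mu$-semistable of slope $\mu(G_1)$, so $\operatorname{Hom}(G_1',G_2(-3))=0$.

By Lemma 2.2 and induction, each HN factor $Q$ of $G$ has a subsheaf $Q'$ of colength at most one with $\operatorname{Ext}^1(Q,Q')=0$. If $Q'=Q$, then $\chi(Q,Q)\ge\hom(Q,Q)>0$. Otherwise $\chi(Q,Q)=\chi(Q,Q')+\operatorname{rk}Q>0$. By (E2), each factor is a sum of copies of an exceptional bundle. The slopes decrease along the filtration, so it splits by (E3). ∎

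## 3. Truncations of a skyscraper sheaf

We now prove Theorem B. For an exceptional bundle $E$ of rank $r$, define $I_x^E$ by the evaluation sequence
$$0\to I_x^E\to E\otimes\operatorname{Hom}(E,\mathcal O_x)\to\mathcal O_x\to0 .$$
This sheaf has rank $r^2$, fails to be locally free exactly at $x$, and satisfies $\operatorname{Hom}^*(E,I_x^E)=0$.

We call $E^{\oplus r}\to\mathcal O_x\to I_x^E[1]$ a triangle of ***type I***. The duality $\mathbb D=R\mathcal Hom(-,\mathcal O)[2]$ fixes $\mathcal O_x$, and we call the dual triangles ***type II***. These have the form $A\to\mathcal O_x\to E^{\oplus r}[2]$ with $E$ exceptional of rank $r$, where
$$\mathcal H^0(A)\cong\mathcal O_x,\qquad\operatorname{Hom}^*(A,E)=0 .$$

**Theorem 3.1.** *An exact triangle $A\to\mathcal O_x\to B$ with $A,B\neq0$ and $\operatorname{Hom}^{\le0}(A,B)=0$ is of type I or of type II.*

*Proof.* Put $K=B[-1]$, and let $A^i$ and $K^i$ be the cohomology sheaves of $A$ and $K$.

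*The cohomology sheaves:* There is an exact sequence
$$0\to K^0\to A^0\to\mathcal O_x\to K^1\to A^1\to0,$$
and $K^i\cong A^i$ for $i\ne0,1$. By A.1, $\bigoplus_i\operatorname{Ext}^1(A^i,K^i)$ is a subquotient of $\operatorname{Hom}^1(A,K)=\operatorname{Hom}(A,B)=0$. So Proposition 2.3 applies to every map $K^i\to A^i$.

It follows that each $A^i$ is a sum of exceptional bundles, with one possible exception: $A^0$ may have a torsion subsheaf $T$ which maps isomorphically onto $\mathcal O_x$. In that case $K^0\cong A^0/T$ and $K^1\cong A^1$, so all cohomology sheaves of $B$ are sums of exceptional bundles. The same then holds for $\mathbb DB$, and the triangle $\mathbb DB\to\mathcal O_x\to\mathbb DA$ satisfies the hypotheses of the theorem.

We may therefore assume that all $A^i$ are sums of exceptional bundles, and must show that the triangle is of type I. The hypothesis implies that
$$\operatorname{Hom}^j(A,A)\to\operatorname{Hom}^j(A,\mathcal O_x)\ \text{ is bijective for } j=0\text{ and injective for } j=1.\tag{3.1}$$
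As the $A^i$ are locally free, $\operatorname{Hom}^j(A,\mathcal O_x)=\operatorname{Hom}(A^{-j},\mathcal O_x)$. So the image of a morphism under (3.1) depends only on the map $A^{-j}\to A^0$ which it induces on cohomology.

*The complex splits:* Fix decompositions of the $A^i$ into indecomposable summands. Suppose that some attaching class $a_i\in\operatorname{Ext}^2(A^i,A^{i-1})$ is non-zero. Among all non-zero components of all attaching classes, choose one,
$$E\to E'[2]\qquad\text{with } E\subseteq A^i,\ E'\subseteq A^{i-1},$$
for which $\mu(E)-\mu(E')$ is maximal. By (2.1) this difference is at least $3$.

Given $g\in\operatorname{Hom}(E',E)$, let $f$ be the composite $A^{i-1}\to E'\to E\to A^i$. We claim that $a_if=0$ and $fa_i=0$.

- A component of $a_if$ is a composite $E'\to E\to E''[2]$. If the second arrow is non-zero, then $\mu(E'')\ge\mu(E')$ by maximality, so $\operatorname{Ext}^2(E',E'')=0$ by (2.1).
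- A component of $fa_i$ is a composite $E''\to E'[2]\to E[2]$. If the first arrow is non-zero, then $\mu(E'')\le\mu(E)$ by maximality, so $\operatorname{Ext}^2(E'',E)=0$ by (2.1).

By A.1 there is a morphism $A\to A[1]$ which induces $f$ in degree $i-1$ and zero in all other degrees. Its image under (3.1) is zero if $i\ne0$. If $i=0$, the image lies in $\operatorname{Hom}(E',\mathcal O_x)$ and depends linearly on $g$. This space has dimension $\operatorname{rk}E'$, which is less than $\hom(E',E)$ by Lemma 2.1.

In either case some $g\ne0$ gives a non-zero element in the kernel of (3.1) for $j=1$. This is a contradiction. So all attaching classes vanish, and $A\cong\bigoplus_iA^i[-i]$.

*Only one summand occurs:* For $i\ne0$, the projection onto $A^i[-i]$ lies in the kernel of (3.1) for $j=0$. Hence $A=A^0$. Moreover, $\operatorname{Hom}(E,A)\to\operatorname{Hom}(E,\mathcal O_x)$ is bijective for every summand $E$ of $A$.

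Let $E'$ be an indecomposable summand of maximal slope, of rank $r'$. Its multiplicity is $\hom(E',A)=r'$. An indecomposable summand $E$ of smaller slope and rank $r$ would give
$$r=\hom(E,A)\ge r'\hom(E,E')>r$$
by Lemma 2.1. So $A\cong E'\otimes\operatorname{Hom}(E',\mathcal O_x)$, and $A\to\mathcal O_x$ is the evaluation map. ∎

## 4. The Harder–Narasimhan filtration of a point

Theorem 3.1 applies to each step of an HN filtration. Here we use it to divide generic stability conditions into three cases, and we settle two of them.

**Definition 4.1.** A stability condition $(Z,P)$ is ***generic*** if $Z(u)$ and $Z(u')$ are linearly independent over $\mathbb R$ whenever $u,u'\in K(\mathsf D)$ are linearly independent.

This excludes countably many real hypersurfaces of central charges. Hence every component of $\operatorname{Stab}(\mathbb P^2)$ contains generic points.

For a generic $\sigma$, a semistable object of primitive class is stable, because the classes of its stable factors are positive integer multiples of its own class. The class of $\mathcal O_x$ is primitive, since $\chi(\mathcal O,\mathcal O_x)=1$.

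The group $\mathrm{PGL}_3$ fixes every stability condition by A.3. It fixes every exceptional bundle by (E1), and it acts transitively on points. So the exceptional bundles and phases occurring below do not depend on $x$.

**Proposition 4.2.** *Let $\sigma$ be generic. Then one of the following holds.*

1. *$\sigma$ is geometric.*
2. *$\mathcal O_x$ has two HN factors, and they form a triangle of type I or II.*
3. *$\mathcal O_x$ has three HN factors, and $\sigma$ is algebraic.*

*Proof.* If $\mathcal O_x$ is semistable, it is stable and (1) holds. Otherwise let $0=A_0\to A_1\to\dots\to A_m=\mathcal O_x$ be the HN filtration, with $m\ge2$. For $0<j<m$, the triangle $A_j\to\mathcal O_x\to B_j$ satisfies the hypotheses of Theorem 3.1.

*Type I occurs only for $j=1$:* Suppose that $A_j\cong E^{\oplus r}$ with $j\ge2$. Then $E$ is unstable, and $A_1$ is the first HN factor of $E^{\oplus r}$. So $A_1$ is invariant under $\mathrm{PGL}_3$, and its cohomology sheaves are locally free.

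The first triangle is therefore not of type II. Thus $A_1\cong E'^{\oplus r'}$ for a semistable exceptional bundle $E'\not\cong E$ of rank $r'$. Since $\operatorname{Hom}^{\le0}(E',B_j)=0$, we have $\operatorname{Hom}(E',A_j)\cong\operatorname{Hom}(E',\mathcal O_x)$, that is,
$$r\hom(E',E)=r'.$$
This forces $\mu(E')<\mu(E)$, and then contradicts Lemma 2.1.

Applying this to the dual stability condition (A.3) shows that type II occurs only for $j=m-1$. Hence $m\le3$, and $m=2$ is case (2).

*Three factors:* Let $m=3$. The first triangle has type I and the second has type II. So the factors are $E^{\oplus r}$, some object $M$, and $E'^{\oplus r'}[2]$, with $E$ and $E'$ exceptional.

The phase of $E$ exceeds that of $E'[2]$, so $\operatorname{Hom}^j(E,E')=0$ for $j\le2$, and hence for all $j$. There are triangles
$$M\to I_x^E[1]\to E'^{\oplus r'}[2]\qquad\text{and}\qquad E^{\oplus r}\to A_2\to M .$$
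The first shows that $M[-1]$ is a sheaf and that $\operatorname{Hom}^*(E,M)=0$. The second shows that $\operatorname{Hom}^*(M,E')=0$.

By (E4) there is an exceptional triple $(E',E'',E)$, and $M$ is then a sum of copies of $E''[1]$. So $E$, $E''[1]$, $E'[2]$ are semistable with decreasing phases. Shifting them into $P(0,1]$ gives objects $E'[n_1],E''[n_2],E[n_3]$ with $n_1>n_2>n_3$. These generate an exceptional heart contained in $P(0,1]$, hence equal to it. ∎

## 5. Two factors and the Kronecker heart fan

It remains to treat case (2) of Proposition 4.2. We first locate a Kronecker heart relative to $\sigma$, up to a bounded error. We then take the tilt which its heart fan assigns to $\operatorname{Im}Z$, and remove the error using Proposition 1.2.

Throughout this section $\sigma=(Z,P)$ is generic, and the HN factors of $\mathcal O_x$ are $E^{\oplus r}$ and $I_x[1]$, where $I_x=I_x^E$. After rotating $\sigma$ we may assume that $I_x[1]$ has phase $1$ for all $x$. So the phase $\varphi(E)$ is greater than $1$.

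Put $v=\operatorname{Im}Z$. By genericity, $v$ vanishes only on classes proportional to $[I_x]$.

### 5.1. The Kronecker heart

Choose an exceptional triple $(F_1,F_2,E)$, and set
$$\mathsf C=\{N\in\mathsf D\mid\operatorname{Hom}^*(E,N)=0\},\qquad\mathsf H=\langle F_2,F_1[1]\rangle .$$
The category $\mathsf C$ is generated by $F_1$ and $F_2$, so it is admissible, and $\mathsf H$ is a heart of finite length in $\mathsf C$.

The objects of $\mathsf H$ are the complexes $F_1^{\oplus a}\to F_2^{\oplus b}$ in degrees $-1,0$. They are the representations of a Kronecker quiver, and $F_2^{\oplus b}$ is a subobject of such a complex. By (E4), $\operatorname{Hom}^{\ge2}(\mathsf H,\mathsf H)=0$. So every indecomposable object of $\mathsf C$ is a shift of an object of $\mathsf H$.

The triangle $E^{\oplus r}\to\mathcal O_x\to I_x[1]$ gives
$$\operatorname{Hom}^*(I_x[1],N)\cong\operatorname{Hom}^*(\mathcal O_x,N)\qquad\text{for }N\in\mathsf C.\tag{5.1}$$

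**Lemma 5.1.**

1. *The class of $I_x$ is primitive, and $I_x[1]$ is $\sigma$-stable.*
2. *$I_x$ lies in $\mathsf H$, and $[I_x]=b[F_2]+a[F_1[1]]$ with $a,b>0$.*
3. *For each $x$ there is a one-dimensional sheaf $M\in\mathsf H$ whose support does not contain $x$.*

*Proof.* (1) A prime dividing $[I_x]=r[E]-[\mathcal O_x]$ divides the rank $r^2$. It then divides $r$, and hence $[\mathcal O_x]$, which is impossible. Stability follows from genericity.

(2) An indecomposable sheaf in $\mathsf C$ either lies in $\mathsf H$, or is the kernel of a surjection $F_1^{\oplus a}\to F_2^{\oplus b}$ and so is locally free. The sheaf $I_x$ is indecomposable by (1) and is not locally free. So it lies in $\mathsf H$, and neither $a$ nor $b$ vanishes.

(3) Let $C$ be a smooth cubic not containing $x$. By Serre duality $\operatorname{Ext}^1(E,E(-3))=0$, so $E|_C$ is simple. A simple bundle on an elliptic curve is stable.

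Let $L\in\operatorname{Pic}^0(C)$ be of infinite order and put $M=E|_C\otimes L$. Then $M$ is stable of the same slope as $E|_C$ but has a different determinant. So $\operatorname{Hom}(E|_C,M)=0$, and $\operatorname{Ext}^1_C(E|_C,M)=0$ by Riemann–Roch. Thus $M\in\mathsf C$, and $M\in\mathsf H$ as in (2). ∎

### 5.2. Bounds on phases

**Lemma 5.2.** *Let $N\in\mathsf H$.*

1. *$N\in P(-1,2]$.*
2. *If $N$ is a sheaf, then $N\in P(-1,1]$.*
3. *If $N$ is a torsion sheaf, then $N\in P[0,1]$.*

*Proof.* *Upper bounds:* Let $X$ be semistable of phase greater than $1$. Define $X'$ by the coevaluation triangle
$$X'\to X\to E\otimes\operatorname{Hom}^*(X,E)^* .$$
Then $\operatorname{Hom}^*(X',E)=0$, and $\operatorname{Hom}^*(X',-)\cong\operatorname{Hom}^*(X,-)$ on $\mathsf C$. For all $x$ and all $j\le0$ we obtain
$$\operatorname{Hom}^j(X',\mathcal O_x)\cong\operatorname{Hom}^j(X',I_x[1])\cong\operatorname{Hom}^j(X,I_x[1])=0 .$$
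So the cohomology sheaves of $X'$ lie in degrees $\le-1$.

It follows that an object of $\mathsf C$ with cohomology sheaves in degrees $\ge0$ receives no non-zero morphism from any such $X$. Hence all its HN factors have phase at most $1$. This applies to $N[-1]$, and to $N$ if $N$ is a sheaf.

*Lower bounds:* Let $Y$ be stable of phase at most $1$, and suppose that $Y$ is not isomorphic to any $I_x[1]$. Let $Y'$ be the image of $Y$ under the right adjoint of $\mathsf C\hookrightarrow\mathsf D$. By (5.1) and Lemma 5.1(1), for all $x$ and all $j\le0$ we have
$$\operatorname{Hom}^j(\mathcal O_x,Y')\cong\operatorname{Hom}^j(I_x[1],Y')\cong\operatorname{Hom}^j(I_x[1],Y)=0 .$$
The left side is the cohomology in degree $j-2$ of the derived fibre of $Y'$ at $x$. So $Y'$ is locally a complex of free sheaves in degrees $\ge-1$. In particular, its cohomology sheaves lie in degrees $\ge-1$, and $\mathcal H^{-1}(Y')$ is torsion-free.

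Therefore $\operatorname{Hom}(N[2],Y)=\operatorname{Hom}(N[2],Y')=0$. If $N$ is a torsion sheaf, then also $\operatorname{Hom}(N[1],Y)=0$, so all HN factors of $N$ have phase at least $0$.

Finally, $\operatorname{Hom}(N[2],I_x[1])=0$, because $N$ and $I_x$ both lie in $\mathsf H$. So $N[2]$ maps to no stable object of phase at most $1$, and all HN factors of $N$ have phase greater than $-1$. ∎

### 5.3. The tilt determined by the central charge

We apply Lemma 1.3 to the heart $\mathsf H$ and the restriction of $v$ to $K(\mathsf C)$.

**Lemma 5.3.**

1. *Each $I_x$ is $v$-stable in $\mathsf H$, and $v(F_2)<0<v(F_1[1])$.*
2. *Every object of $\overline{\mathsf F}_v$ is a sheaf.*
3. *$Z$ is a stability function on $\mathsf H_v$, and $\mathsf H_v\subseteq P(-1,2]$.*

*Proof.* (1) Choose $M$ as in Lemma 5.1(3). By (5.1), $\operatorname{Hom}^*(I_x,M)=0$. So the functionals $v$ and $\chi(-,M)$ on the rank two lattice $K(\mathsf C)$ both vanish on $[I_x]$.

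Lemma 5.2(3) gives $v(M)\ge0$. The inequality is strict, because $M$ has rank zero and so $[M]$ is not proportional to $[I_x]$. On the other hand, $\chi(M,M)=-c_1(M)^2<0$. Hence $v$ is a negative multiple of $\chi(-,M)$ on $K(\mathsf C)$.

Let $N\subseteq I_x$ be a subobject in $\mathsf H$. Then $\operatorname{Hom}^1(N,M)$ is a quotient of $\operatorname{Hom}^1(I_x,M)=0$. So $\chi(N,M)\ge0$ and $v(N)\le0$. Thus $I_x$ is $v$-semistable, and it is $v$-stable because its class is primitive.

Taking $N=F_2$ gives $v(F_2)\le0$, and the inequality is strict by genericity. Then $v(F_1[1])>0$ follows from $v(I_x)=0$ and Lemma 5.1(2).

(2) Let $N\in\overline{\mathsf F}_v$ be given by a map $F_1^{\oplus a}\to F_2^{\oplus b}$ which is not injective. Then this map has a kernel on every fibre. By (5.1),
$$\operatorname{Hom}(I_x,N)\cong\operatorname{Hom}^1(\mathcal O_x,N)\ne0\qquad\text{for all }x.$$
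The image of a non-zero map $I_x\to N$ has $v\ge0$, being a quotient of $I_x$. It has $v\le0$, being a subobject of $N$. Since $I_x$ is $v$-stable, the map is injective.

The sum of all these subobjects of $N$ is a quotient of a finite direct sum of sheaves $I_x$, and lies in $\overline{\mathsf F}_v$. So it is $v$-semistable. But it contains infinitely many non-isomorphic $v$-stable subobjects, which is impossible in a length category.

(3) Non-zero objects of $\mathsf T_v$ have $v>0$. Let $0\ne N\in\overline{\mathsf F}_v$. Either $v(N[1])>0$, or $[N]$ is a positive multiple of $[I_x]$ and $Z(N[1])$ is a negative real number. So $Z$ is a stability function on $\mathsf H_v$.

By Lemma 5.2(1), $\mathsf T_v\subseteq P(-1,2]$. By (2) and Lemma 5.2(2), $\overline{\mathsf F}_v[1]\subseteq P(0,2]$. ∎

**Proposition 5.4.** *The stability condition $\sigma$ is algebraic.*

*Proof.* *Identifying the heart:* Let $k$ be the integer with $\varphi(E)-k\in(0,1]$. Since $\varphi(E)>1$, we have $k\ge1$. Objects of $\mathsf H_v$ have cohomology sheaves in degrees $\le0$, so $\operatorname{Hom}^{\le0}(\mathsf H_v,E[-k])=0$. By A.2,
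$$\mathsf B=\langle\mathsf H_v,E[-k]\rangle$$
is a heart in $\mathsf D$. By Lemma 5.3(3), $Z$ is a stability function on $\mathsf B$, and $\mathsf B\subseteq P(-1,2]$. Thus $\mathsf B$ and $P(0,1]$ are nearby, and Proposition 1.2(3) gives $\mathsf B=P(0,1]$.

*An algebraic model:* By Lemma 5.3(1), $Z(F_2[1])$ has argument $\pi\psi_2$ with $0<\psi_2<1$, and $Z(F_1[2])$ has argument $\pi\psi_1$ with $1<\psi_1<2$. A positive combination of these two numbers equals $Z(I_x[1])\in\mathbb R_{<0}$. Hence $\psi_1-\psi_2<1$.

Choose $t\in(0,1)$ with $\psi_1,\psi_2\in(t,t+1]$. Let $k'$ be the integer with $\varphi(E)-k'\in(t,t+1]$. Then $k'\in\{k-1,k\}$, so $k'\ge0$ and
$$\mathsf E=\langle F_1[2],F_2[1],E[-k']\rangle$$
is an exceptional heart. By A.2 there is a stability condition $\sigma'=(Z,P')$ with $P'(t,t+1]=\mathsf E$.

*Comparison:* We have $\mathsf H[1]\subseteq\mathsf E$, and $E[-k]$ lies in $\mathsf E$ or in $\mathsf E[-1]$. Therefore
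$$\mathsf B\subseteq\langle\mathsf E,\mathsf E[-1]\rangle=P'(t-1,t+1]\subseteq P'(-1,2].$$
A second use of Proposition 1.2(3) gives $\mathsf B=P'(0,1]$. So $\sigma$ and $\sigma'$ have the same heart and the same central charge, and hence $\sigma=\sigma'$. ∎

**Example 5.5 (the structure sheaf).** For $E=\mathcal O$ we can take $F_1=\mathcal O(-2)$ and $F_2=\mathcal O(-1)$. Then $\mathsf H$ consists of representations of the 3-Kronecker quiver, and $I_x$ is the ideal sheaf, with $(a,b)=(1,2)$. This is an imaginary root, as is $[I_x]$ in general: $\chi(I_x,I_x)=-r^2$. The vector $v$ therefore lies in the part of the heart fan which is filled by rays, outside the $g$-fan, and $\mathsf H_v$ does not have finite length.

**Remark 5.6 (the bound is sharp).** The exceptional hearts $\langle E_1[2],E_2[1],E_3\rangle$ and $\langle E_1[2],E_2[1],E_3[-2]\rangle$ are distinct but have the same stability functions. So Proposition 1.2(3) fails if one more shift is allowed in Definition 1.1.

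## 6. The stability manifold

We assemble the three cases and deduce Theorem A.

**Theorem 6.1.** *$\operatorname{Stab}(\mathbb P^2)=\operatorname{Stab}^\dagger(\mathbb P^2)$. In particular, every stability condition is geometric or algebraic, and $\operatorname{Stab}(\mathbb P^2)$ is contractible.*

*Proof.* Each component contains a generic stability condition $\sigma$. In cases (1) and (3) of Proposition 4.2, $\sigma$ is geometric or algebraic. In case (2) it is algebraic by Proposition 5.4, applied to $\sigma$ for type I and to the dual of $\sigma$ for type II.

By Li's theorem (A.3), $\sigma\in\operatorname{Stab}^\dagger(\mathbb P^2)$. So this is the only component, and the remaining assertions follow from the same theorem. ∎

**Corollary 6.2.** *Every heart of finite length in $\mathsf D$ is an exceptional heart.*

*Proof.* The classes of the simple objects of such a heart $\mathsf A$ form a basis of $K(\mathsf D)$. Sending each of them to $-1$ defines a stability condition with $P(1)=\mathsf A$. It has only three stable objects up to shift, so it is not geometric. By Theorem 6.1, some $P(t,t+1]$ is an exceptional heart, and every such category is a shift of $\mathsf A$. ∎

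## Appendix A. Homological algebra

### A.1. Complexes on a surface

Let $A,K$ be bounded complexes on a smooth projective surface, with cohomology sheaves $A^i,K^i$. There is a spectral sequence
$$E_2^{p,q}=\bigoplus_i\operatorname{Ext}^p(A^i,K^{i+q})\ \Longrightarrow\ \operatorname{Hom}^{p+q}(A,K),$$
concentrated in the columns $p=0,1,2$; see [IU, §3]. In particular, the column $p=1$ survives to the limit.

The truncation triangles of $A$ and $K$ define ***attaching classes*** $a_i\in\operatorname{Ext}^2(A^i,A^{i-1})$ and $k_i\in\operatorname{Ext}^2(K^i,K^{i-1})$. The only differential sends $(f_i)\in E_2^{0,q}$ to the family $k_{i+q}f_i\pm f_{i-1}a_i$. Its kernel consists of the families induced by morphisms $A\to K[q]$. Applied to the identity maps, this shows that $A\cong\bigoplus_iA^i[-i]$ if all $a_i$ vanish.

### A.2. Gluing

Let $\mathsf D_1,\mathsf D_2$ form a semiorthogonal decomposition with $\operatorname{Hom}(\mathsf D_2,\mathsf D_1)=0$. If $\mathsf H_i\subseteq\mathsf D_i$ are hearts with $\operatorname{Hom}^{\le0}(\mathsf H_1,\mathsf H_2)=0$, then $\langle\mathsf H_1,\mathsf H_2\rangle$ is a heart [CP, Lemma 2.1].

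An exceptional heart $\mathsf E$ is a heart of finite length whose simple objects are its three generators. If $e^{-\pi it}Z$ is a stability function on $\mathsf E$, then there is a stability condition $(Z,P)$ with $P(t,t+1]=\mathsf E$ [Ma, §3].

### A.3. Stability conditions

*Deformation* [Br1]. A stability condition is determined by $Z$ and $P(0,1]$. The map $(Z,P)\mapsto Z$ is a local homeomorphism to $\operatorname{Hom}(K(\mathsf D),\mathbb C)$.

*Invariance* [Po, §3.5]. If a connected algebraic group acts on a smooth complex projective variety, then it preserves each category $P(\varphi)$ of each numerical stability condition with the support property.

*Duality.* The ***dual*** of $(Z,P)$ has central charge $\overline{Z\circ\mathbb D}$, and its semistable objects of phase $\varphi$ are $\mathbb D\,P(-\varphi)$. This involution dualises HN filtrations. It preserves the properties of being generic, geometric and algebraic.

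*Li's theorem* [Li1]. The union of the geometric and the algebraic stability conditions is a connected component $\operatorname{Stab}^\dagger(\mathbb P^2)$ of $\operatorname{Stab}(\mathbb P^2)$, and this component is contractible.
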